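\documentclass[pra,preprint,amsmath,amssymb,aps,nofootinbib]{revtex4-1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\saw}{saw}
\DeclareMathOperator{\st}{st}
\providecommand{\ket}[1]{| #1 \rangle}
\numberwithin{equation}{section}

\begin{document}

\title{R\'ENYI ENTROPIES AFTER A QUENCH FOR THE QUANTUM NON-LINEAR SCHR\"ODINGER EQUATION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the R\'enyi entanglement entropies of the repulsive quantum non-linear Schr\"odinger equation when it evolves from a uniform condensate on a large ring. The result is a variational formula, proved for every coupling, every density, every index $\alpha\ge1/2$ other than $1$, and all times of the order of the circumference. At early times it gives the growth rate conjectured by Bertini, Klobas, Alba, Lagnese and Calabrese. For a short interval it gives the R\'enyi entropy of the stationary ensemble. The main step is to show that the Bethe transform has subexponential Schmidt rank on every macroscopic sector, however improbable that sector may be.
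\end{abstract}

\maketitle

\section{Introduction}

The quantum non-linear Schr\"odinger equation (QNLS), or Lieb--Liniger gas \cite{LL}, has infinitely many conservation laws $H_1,H_2,H_3,\dotsc$, whose eigenvalues are the power sums of the Bethe rapidities. Davies and Korepin \cite{DK} showed how much care their construction requires from $H_4$ onwards. Because of these laws the gas never forgets its distribution of rapidities, and this governs the way in which it becomes entangled. Calabrese and Cardy \cite{CC} proposed that entanglement is carried by pairs of quasi-particles, and Alba and Calabrese \cite{AC1} made this into a precise prediction for the von Neumann entropy.

The R\'enyi entropies, which are the ones measured in experiments \cite{Islam}, do not fit this picture when there are interactions \cite{KB,BKALC}. Two conjectures have taken its place. Their value at late times should be that of the stationary ensemble, which was computed in ref.~\cite{AC2}. Their initial rate of growth should follow from the same computation with space and time exchanged \cite{BKALC}. Exact results are available for free models \cite{FC} and for the Rule 54 cellular automaton \cite{KBP,KB}; see ref.~\cite{AALR} for a recent discussion. We know of no proof of either conjecture for an interacting Hamiltonian, and of no prediction for the times in between. In this paper we find the R\'enyi entropies of the QNLS at all times, and deduce both formulae.

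Let us state the problem. We take an even number $N$ of bosons on a ring of length $L$, with fixed density $n=N/L$ and Hamiltonian
\begin{equation}
H_2=-\sum_{j}\frac{\partial^2}{\partial x_j^2}+2c\sum_{j>l}\delta(x_j-x_l),\qquad c>0 .
\end{equation}
The initial state $\Psi_0$ is the normalised constant function. Fix $0<\ell<1$ and $\tau\ge0$, and let $\varrho$ be the reduced density matrix of $\Psi_t=e^{-itH_2}\Psi_0$ on the interval $(0,\ell L)$ at time $t=\tau L$. The R\'enyi entropy is $S_\alpha=(1-\alpha)^{-1}\log\tr\varrho^\alpha$. We use the notation
\begin{gather}
\theta(y)=2\arctan\frac yc,\qquad \varphi=\theta',\qquad Tq=\frac{\varphi*q}{2\pi},\qquad
g(\lambda)=\log\biggl[\frac{\lambda^2}{c^2}\biggl(\frac{\lambda^2}{c^2}+\frac14\biggr)\biggr],\nonumber\\
\eta(f)=-f\log f-(1-f)\log(1-f),\qquad \st(y)=\lfloor y\rfloor+\tfrac12,\qquad \saw(y)=\st(y)-y ,
\end{gather}
except that $\st(y)=y$ at integers.

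By a \emph{profile} we mean a function $\rho(u,\lambda)\ge0$ on $(\mathbb R/\mathbb Z)\times\mathbb R$, even in $\lambda$, with $\iint\rho=n$ and $\iint\rho\log(1+|\lambda|)<\infty$, which obeys the exclusion principle
\begin{equation}
\rho(u,\lambda)\le\rho_s(\lambda):=\frac1{2\pi}+(T\bar\rho)(\lambda),\qquad \bar\rho(\lambda)=\int_0^1\rho(u,\lambda)\,du .
\end{equation}
Its occupation function is $f=\rho/\rho_s$ and its entropy density \cite{YY} is $s=\rho_s\eta(f)$. One should think of $\rho$ as a distribution of pairs $\pm\lambda$, emitted at $t=0$ from points with a free coordinate $u$. For real $a$, let $b_a$ be the solution of
\begin{equation}\label{curve}
2\pi\rho_s(\lambda)\,b(\lambda)=a-2\tau\lambda+\iint\varphi(\lambda-\mu)\bigl[b(\mu)+\saw(b(\mu)-u)\bigr]\rho(u,\mu)\,du\,d\mu
\end{equation}
for which $b+2\tau\lambda$ is bounded. We shall see that it exists, is unique and increases with $a$, and that $b_{a+1}=b_a+1$. The quasi-particle $(b_a(\lambda),\lambda)$ is the one which reaches the point $aL$ at time $t$. Let $\Omega_\lambda$ be the arc from $b_0(\lambda)$ to $b_\ell(\lambda)$. The pairs with exactly one member in the interval form the set
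\begin{equation}
\Sigma=\{(u,\lambda):\lambda>0,\ u\in\Omega_\lambda\,\triangle\,\Omega_{-\lambda}\},
\end{equation}
and we write $\Sigma'$ for the rest of the half-cylinder $\lambda>0$. Both sets depend on $\rho$. Finally, put
\begin{equation}\label{Gamma}
\Gamma_\alpha[\rho]=\iint_\Sigma s+\alpha\iint_{\Sigma'}s-\frac\alpha2\iint g\rho-\alpha n\log\frac{ec}{n}.
\end{equation}

\medskip\noindent\textbf{Theorem 1.} \emph{For all $c,n>0$, $0<\ell<1$, $\tau\ge0$ and $\alpha\ge1/2$,}
\begin{equation}\label{main}
\lim_{L\to\infty}\frac1L\log\tr\varrho^\alpha=\Gamma_\alpha(\ell,\tau):=\sup_\rho\Gamma_\alpha[\rho].
\end{equation}

To state the two consequences we need three integral equations, each of which has a unique integrable solution. The stationary occupation function of ref.~\cite{DWBC} is $f_*=1-e^{-K_*}$, where
\begin{equation}\label{TBA}
K_*=\log\bigl[1+(n/c)^2e^{-g+TK_*}\bigr].
\end{equation}
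Let $\mathcal K$ be the even function, and $\mathcal L$ the odd function, which satisfy
\begin{equation}\label{TBAa}
\mathcal M(\lambda)=\log\bigl[(1-f_*)^\alpha+f_*^\alpha\,e^{T\mathcal M}\bigr](\lambda)\qquad\text{for }\lambda>0 .
\end{equation}

\noindent\textbf{Theorem 2.} \emph{For all $c,n>0$,}
\begin{align}
\lim_{\tau\downarrow0}\frac{\Gamma_\alpha(\ell,\tau)}{\tau}&=2\int\frac{d\lambda}{2\pi}\,2\lambda\,\mathcal L(\lambda)&&(\alpha>\tfrac12,\ 0<\ell<1),\label{slope}\\
\lim_{\ell\downarrow0}\frac{\Gamma_\alpha(\ell,\tau)}{\ell}&=\int\frac{d\lambda}{2\pi}\,\mathcal K(\lambda)&&(\alpha\ge\tfrac12,\ \tau>0).\label{sat}
\end{align}

After division by $1-\alpha$, eq.~\eqref{slope} is the growth rate of ref.~\cite{BKALC}, counted once for each end of the interval, and \eqref{sat} is the entropy density of ref.~\cite{AC2}. The order of limits should be noted. We let $L$, $t$ and the interval grow in proportion, as in ref.~\cite{MAC}, and only then make $\tau$ or $\ell$ small. We do not treat the limit in which $L\to\infty$ comes first.

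Several ideas used here are due to others. The last two terms of \eqref{Gamma} come from the quench action \cite{CE,DWBC}. Eq.~\eqref{curve} is a periodic form of the fixed point equation by which H\"ubner and Doyon \cite{HD} solve generalised hydrodynamics \cite{CDY,BCDF}, and the free coordinate goes back to ref.~\cite{DSY}. The principle that an atypical initial profile is transported by the ordinary Euler equations is that of ballistic macroscopic fluctuation theory \cite{BMFT}. The stationary phase equations for Bethe wave packets were found by Doyon and H\"ubner \cite{DH}, who identified the sum over $N!$ permutations as the obstacle to a derivation. We deal with this sum by making every error smaller than $L^{-JL}$ for every fixed $J$. Such quantities will be called \emph{negligible}.

Section \ref{s2} collects what we need about Bethe states, and section \ref{s3} deals with eq.~\eqref{curve}. In section \ref{s4} we expand the condensate in wave packets and state the main estimate, which is proved in section \ref{s5}. Theorems 1 and 2 are deduced in sections \ref{s6} and \ref{s7}. The only results on the model that we quote are the orthonormality and completeness of the Bethe states, and their overlaps with $\Psi_0$. Throughout, $C$ stands for a constant independent of $L$.

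\section{Bethe states and the condensate}\label{s2}

We regard wave functions as elements of $L^2(\Delta)$, where $\Delta=\{0<x_1<\dots<x_N<L\}$. If $N_1$ particles lie in $(0,\ell L)$, they are the first $N_1$. A wave function $\Psi$ is thus an integral kernel in two groups of variables. Its singular values, for all $N_1$ together, are its Schmidt coefficients, and we write $\|\Psi\|_\sigma$ for their $\ell^\sigma$ norm, $1\le\sigma\le\infty$. These are Schatten norms, so the triangle and H\"older inequalities hold, and $\tr\varrho^\alpha=\|\Psi_t\|_{2\alpha}^{2\alpha}$.

With $\varphi_{jl}=\varphi(\lambda_j-\lambda_l)$, the Bethe equations and their Jacobian are
\begin{equation}\label{BE}
k_j=\lambda_j+\frac1L\sum_l\theta(\lambda_j-\lambda_l),\qquad
G_{jl}=\frac{\partial k_j}{\partial\lambda_l}=\delta_{jl}\Bigl(1+\frac1L\sum_m\varphi_{jm}\Bigr)-\frac{\varphi_{jl}}L .
\end{equation}
The matrix $G$ is symmetric and $G\ge1$. Hence \eqref{BE} has a unique solution $\lambda(k)$ for every $k\in\mathbb R^N$, which is odd and commutes with permutations. Put $E=\sum\lambda_j^2$, $\Theta=\frac12\sum_{j>l}\theta(\lambda_j-\lambda_l)$ and
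\begin{equation}
\phi(x,k)=\det(LG)^{-1/2}e^{i\lambda\cdot x+i\Theta},\qquad \psi_k(x)=\sum_P(-1)^P\phi(x,Pk),
\end{equation}
where $P$ runs over permutations. Let $\mathcal Q=(2\pi/L)(\mathbb Z+\frac12)$. The $\psi_k$ with $k_1<\dots<k_N$ in $\mathcal Q$ form an orthonormal basis \cite{Kor,Dor}, and $H_2\psi_k=E\psi_k$. The \emph{Bethe transform} is the unitary map $U:\ket{k_1}\wedge\dots\wedge\ket{k_N}\mapsto\psi_k$ from $\wedge^N\ell^2(\mathcal Q)$ to $L^2(\Delta)$. If the permutations are grouped according to the set of rapidities in the first $N_1$ places, each group sums to a product. So $\psi_k$ has Schmidt rank at most $2^N$.

\medskip\noindent\textbf{Lemma 1.} \emph{There is $r_0>0$, depending only on $c$ and $n$, such that for every real $p$ the functions $\lambda(k)$ and $(\det G)^{-1/2}$ are holomorphic in $|k-p|_\infty<r_0$, and there}
\begin{equation}
|\lambda(k)-\lambda(p)|_\infty\le2|k-p|_\infty,\qquad|\det G|\ge2^{-N},\qquad|\nabla_kE-2k|_\infty\le C .
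\end{equation}

\noindent\emph{Proof.} Let $G_0$ be the value of $G$ at $p$. Its off-diagonal entries are negative and its rows sum to one, so $G_0^{-1}$ has norm one on $\ell^\infty$. For $r_0<c/8$ small enough, $\|G-G_0\|\le\frac12$ whenever $|\lambda-\lambda(p)|_\infty\le2r_0$. Then $\lambda\mapsto\lambda-G_0^{-1}(k(\lambda)-k)$ is a contraction of the ball of radius $2|k-p|_\infty$ about $\lambda(p)$, and its fixed point is the required continuation. The eigenvalues of $G_0^{-1}G$ lie within $\frac12$ of $1$, which gives the statements on the determinant, and $\|G^{-1}\|\le2$. Finally $\nabla_kE=2\lambda-2G^{-1}(G-1)\lambda$. Both $(G-1)\lambda$ and $\lambda-k$ are bounded, because $y\varphi(y)$ and $\theta(y)$ are. $\square$

\medskip
Call $k$ \emph{paired} if $k=(-k_1,k_1,\dots,-k_{N/2},k_{N/2})$ with $k_j>0$. The rapidities are then paired too. Let $G^\pm$ be the restrictions of $G$ to vectors which are even or odd under exchange of partners. It is shown in refs.~\cite{DWBC,Bro} that $\langle\psi_k,\Psi_0\rangle$ vanishes unless $k$ is paired up to order, which reflects the vanishing of the odd conservation laws, and that for paired $k$ its modulus is
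\begin{equation}\label{overlap}
W_0(k)=\Bigl(\frac{N!}{(cL)^N}\Bigr)^{1/2}\frac{\det G^+}{(\det G)^{1/2}}\prod_{j=1}^{N/2}e^{-g(\lambda_j)/2}.
\end{equation}
The phase of the overlap is the same for all paired $k$. Indeed $\bar\psi_k=\psi_{-k}=(-1)^{N/2}\psi_k$, so $i^{-N/2}\int_\Delta\psi_k$ is real. It is continuous in $1/c\ge0$, and is not zero for finite $c$ by \eqref{overlap}. At $c=\infty$, de Bruijn's Pfaffian formula \cite{dB} gives $\int_\Delta\psi_k=L^{-N/2}\prod_j(2iL/k_j)$. Hence $i^{-N/2}\int_\Delta\psi_k>0$ for all $c$.

We need two estimates for $W_0$. Write $G=G_d-G_\varphi$, where $G_d$ is the diagonal term displayed in \eqref{BE}. The matrix $G_\varphi=(\varphi_{jl}/L)$ is positive semi-definite with trace $2n/c$, and $1\le G\le G_d\le1+2n/c$. So the eigenvalues of $G_d^{-1}G_\varphi$ lie in $[0,1-1/C]$ and have bounded sum. It follows that $\det G^+/\det G^-$ lies between two positive constants. Next, for paired rapidities,
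\begin{equation}\label{ratio}
\frac{k_j}{\lambda_j}=1+\frac1L\sum_l\int_0^1\varphi(y\lambda_j-\lambda_l)\,dy .
\end{equation}
With $\gamma(k)=1/(k(1+k))$ we therefore have, for real $k_j>0$,
\begin{equation}\label{W0}
W_0(k)=\prod_j\gamma(k_j)\,\exp\Bigl(-\frac{Ln}2\log\frac{ec}n-\sum_j\bigl[\tfrac12g(\lambda_j)+\log\gamma(k_j)\bigr]+O(\log L)\Bigr),
\end{equation}
and each square bracket is bounded. The right side of \eqref{ratio} is also bounded in the polydisc of Lemma 1. So, as a function of $k_1,\dots,k_{N/2}$ near a point $p$ with positive entries,
\begin{equation}\label{W0c}
W_0(k)\prod_jk_j\ \text{ is holomorphic, and bounded by }\ e^{CL}\prod_j(1+p_j)^{-1}.
\end{equation}

\section{Transport of a profile}\label{s3}

Eq.~\eqref{curve} makes sense when $\rho\,du\,d\mu$ is replaced by any positive measure of mass $n$. We shall need it for discrete measures as well as for profiles.

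\medskip\noindent\textbf{Lemma 2.} (i) \emph{For a profile, \eqref{curve} has a unique solution with $b_a+2\tau\lambda$ bounded. It is real analytic, and $b_{a+1}=b_a+1$.}

\noindent(ii) \emph{If $a'>a$ then $b_{a'}-b_a\ge(a'-a)/(2\pi\rho_s)$. If $\lambda>0$ then $b_a(-\lambda)\ge b_a(\lambda)$.}

\noindent(iii) \emph{Suppose that a sequence of measures of mass $n$ converges weakly to a profile, that $a$ and $\tau$ converge, and that the corresponding equations have solutions $b$ with $b+2\tau\lambda$ bounded. Then $b+2\tau\lambda$ converges uniformly to the same function for the limit.}

\medskip\noindent\emph{Proof.} In terms of $\beta=b+2\tau\lambda-a$ the equation reads
\begin{equation}\label{beta}
2\pi\rho_s(\lambda)\beta(\lambda)=\iint\varphi(\lambda-\mu)\bigl[\beta(\mu)+2\tau(\lambda-\mu)+\saw(b(\mu)-u)\bigr]\rho\,du\,d\mu .
\end{equation}
The last two terms contribute at most $C_0=n(2\tau+1/c)$, and $\iint\varphi(\lambda-\mu)\rho=2\pi\rho_s-1$ is bounded. So every bounded solution has $|\beta|\le C_0$. It is real analytic, with a Lipschitz constant depending only on $c,n,\tau$. The right side of \eqref{curve} is non-decreasing in $b$, and for a profile it is continuous in $b$. Iteration from $\beta=-C_0$ therefore increases to a solution.

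The derivative of $\int_0^1[b+\saw(b-u)]\rho(u,\mu)\,du$ with respect to $b$ is $\rho(b,\mu)$. Subtracting two equations, we find
\begin{align}
w&=\frac{a'-a}{2\pi}+Tq,& w&=\rho_s\,(b_{a'}-b_a),& q&=\int_{b_a(\lambda)}^{b_{a'}(\lambda)}\rho\,du,\label{even}\\
w_a&=\frac{2\tau\lambda}\pi+Tq_a,& w_a&=\rho_s\,(b_a(-\lambda)-b_a(\lambda)),& q_a&=\int_{b_a(\lambda)}^{b_a(-\lambda)}\rho\,du .\label{odd}
\end{align}
In \eqref{even}, $q$ is integrable and lies between $0$ and $w$. If $a'\ge a$, the negative parts satisfy $w^-\le Tq^-\le Tw^-$. Thus $w^-$ vanishes at infinity, and at its maximum we obtain a contradiction unless $w^-=0$, because $\int\varphi=2\pi$. This proves uniqueness, hence $b_{a+1}=b_a+1$, and the first half of (ii). On odd functions $T$ acts with the kernel $[\varphi(\lambda-\mu)-\varphi(\lambda+\mu)]/2\pi$, which is positive for $\lambda,\mu>0$. The same argument applied to \eqref{odd} gives the second half.

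In (iii) the functions $\beta$ are bounded and equicontinuous. They tend to zero at infinity uniformly, by \eqref{beta} and tightness. Along a uniformly convergent subsequence we may pass to the limit in \eqref{beta}, since the jumps of $\saw(b(\mu)-u)$ lie on a curve, which has $\rho$-measure zero. Uniqueness identifies the limit. $\square$

\section{Wave packets}\label{s4}

Let $M=\lceil L^{1/2}\rceil$, $M'=\lceil L^{1/3}\rceil$ and $h=2\pi(M+M')/L$. Divide the positive half-line into \emph{windows} of length $h$, each containing $M+M'$ points of $\mathcal Q$. A window with centre $p$ is \emph{active} if $h<p\le\log L$. Choose a smooth function $0\le\chi\le1$, supported in $[-h/2,h/2]$, such that
\begin{equation}
\sum_{m\in\mathbb Z}\chi(k+2\pi mM/L)^2=1,\qquad|\chi^{(j)}|\le C_jL^{2j/3}.
\end{equation}
This is possible because the window is longer than the period by $2\pi M'/L$. As in Meyer's construction of wavelets, the $M$ vectors
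\begin{equation}
e_\nu(k)=M^{-1/2}\chi(k-p)\,e^{-ikLu},\qquad u=0,\tfrac1M,\dots,\tfrac{M-1}M,
\end{equation}
are then orthonormal. In an active window we call them \emph{regular} modes, with momentum $p_\nu=p$ and position $u_\nu=u$, and we complete them to an orthonormal basis of the window by $M'$ further modes with $p_\nu=p$. In the other windows we use the vectors $\ket k$, with $p_\nu=k$, and call them \emph{frozen}. We put $u_\nu=0$ if $\nu$ is not regular. Each mode has a mirror image $e_{-\nu}(k)=\overline{e_\nu(-k)}$, with $p_{-\nu}=-p_\nu$ and $u_{-\nu}=u_\nu$.

For a set $\omega$ of $N/2$ modes with positive momenta, let $e_\omega=\bigwedge_{\nu\in\omega}e_{-\nu}\wedge e_\nu$. In each window $\sum_k\ket{-k}\wedge\ket k=\sum_\nu e_{-\nu}\wedge e_\nu$. Taking exterior powers, we have, up to a constant phase,
\begin{equation}\label{expand}
\Psi_t=Ue^{-itE}W_0\sum_\omega e_\omega .
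\end{equation}
Here $W_0$ is the operator of multiplication by the function \eqref{overlap} of the $N/2$ positive quantum numbers.

Next we group the modes into \emph{boxes}. Divide the circle into $\lceil\log L\rceil$ equal arcs. The regular modes of one window with $u_\nu$ in one arc form a box, the other modes of an active window form a box, and each frozen mode is a box by itself. The \emph{pattern} of $\omega$ is the number of its elements in each box. Let $F$ be the set of its frozen modes beyond the last active window. There are $O(L^{1/2}\log^2L)$ boxes below these, so the number of patterns with given $F$ is $e^{o(L)}$.

Consider a sequence of patterns, with $L\to\infty$, for which
\begin{equation}\label{tight}
\sum_{\nu\in\omega}\log(1+p_\nu)\le BL
\end{equation}
with $B$ fixed. Only $o(L)$ of the occupied modes are then not regular. List the modes of $\omega$ and their mirror images as $(u_j,p_j)$, $1\le j\le N$, and form the measure $L^{-1}\sum_j\delta_{(u_j,\lambda_j(p))}$. Along a subsequence it has a weak limit $\rho$, which is the same for all $\omega$ with the given patterns. By \eqref{BE} we have $p_j=\xi(\lambda_j)+o(1)$ uniformly, where
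\begin{equation}
\xi(\lambda)=\lambda+(\theta*\bar\rho)(\lambda),\qquad\xi'=2\pi\rho_s .
\end{equation}
Since the modes have density $L/2\pi$ in the $(u,p)$ plane, $\rho$ is a profile. We say that the patterns \emph{converge} to $\rho$. We shall use $k=\xi(\lambda)$ as an alternative coordinate, in which $\rho\,d\lambda=f\,dk/2\pi$ and $s\,d\lambda=\eta(f)\,dk/2\pi$.

Fix $R>1$. Modes with $|p_\nu|\le R$ belong to the \emph{head}, and the others to the \emph{tail}. A box of regular head modes, or the mirror image of one, is \emph{inside} if its centre lies in $\Omega=\{(u,\lambda):u\in\Omega_\lambda\}$. All other modes are \emph{outside}. A box is \emph{shared} if exactly one of it and its mirror image is inside. Let $\mathcal N$ be the number of ways to fill the shared boxes according to the pattern, and $\mathcal N'$ the number of ways to fill the remaining boxes of the head. Each is a product of binomial coefficients.

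\medskip\noindent\textbf{Proposition.} \emph{Let the patterns converge to $\rho$. Fix any choice $\omega_T$ of tail modes which agrees with the pattern, and let $\Phi$ be the sum of $e_\omega$ over all $\omega$ with this pattern and this tail. Let $W$ be either $1$ or $W_0/\max W_0$, where the maximum is over the quantum numbers allowed by the pattern. Then, for $1\le\sigma\le\infty$,}
\begin{equation}\label{prop}
\|Ue^{-itE}W\Phi\|_\sigma\le2^{|\omega_T|}\,e^{o(L)}\,\mathcal N^{1/\sigma}\mathcal N'^{1/2}.
\end{equation}

The choice of $\omega_T$ for each $L$ is arbitrary, so the error $o(L)$ is uniform in $\omega_T$.

\section{Schmidt rank of the Bethe transform}\label{s5}

We now prove the Proposition. Let $\mathcal H_1$ be spanned by the exterior products of inside modes which fill the boxes according to the pattern, a box and its mirror image being filled independently. Define $\mathcal H_2$ in the same way from the outside modes, with the tail held fixed. Then $\Phi\in\mathcal H_1\otimes\mathcal H_2$. It is a product over boxes, and has $\mathcal N$ non-zero Schmidt coefficients, all equal to $\mathcal N'^{1/2}$.

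Let $V$ be the restriction of $Ue^{-itE}W$ to $\mathcal H_1\otimes\mathcal H_2$, so that $\|V\|\le1$. It sends a basis vector to the alternating sum, over all orderings $\nu=(\nu_1,\dots,\nu_N)$ of its modes, of
\begin{equation}\label{I}
I(x;\nu)=\sum_{k\in\mathcal Q^N}A(k)\,e^{iY(k)-it\sum k_j^2}\prod_je_{\nu_j}(k_j),
\end{equation}
where $A=W\det(LG)^{-1/2}$ and $Y=\lambda\cdot x+\Theta-t(E-\sum k_j^2)$. The volume of $\Delta$, the dimension of $\mathcal H_1\otimes\mathcal H_2$, the number of orderings and the number of non-zero terms in \eqref{I} are all at most $L^N$. A uniformly negligible change in the summand therefore makes a negligible change in $V$.

Write $k=p+\kappa$, where $p_j=p_{\nu_j}$, and keep $\kappa_j=0$ for frozen modes. Only $|\kappa|_\infty\le h/2$ contributes to \eqref{I}. By Lemma 1, \eqref{W0} and \eqref{W0c}, the function $A$ is holomorphic and bounded by $e^{CL}$ for $|\kappa|_\infty\le h$. Lemma 1 also gives $|Y(k)-Y(p)|\le CL^2$ for $|\kappa|_\infty<r_0$. Since $h^2=O(1/L)$, Cauchy's estimate yields
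\begin{equation}\label{taylor}
Y(k)=Y(p)+\nabla Y(p)\cdot\kappa+O(L),\qquad t\sum_j\kappa_j^2=O(L)\qquad(|\kappa|_\infty\le h).
\end{equation}

Suppose that exactly $N_1$ of the $x_j$ lie in $(0,\ell L)$. Call $j$ \emph{misplaced} if $j\le N_1$ and $\nu_j$ is outside, or if $j>N_1$ and $\nu_j$ is inside.

\medskip\noindent\textbf{Lemma 3.} \emph{For each $\epsilon>0$, $I(x;\nu)$ is uniformly negligible when more than $\epsilon L$ head modes are misplaced.}

\medskip\noindent\emph{Proof.} At $k=p$ the gradient of $Y-t\sum k_j^2$ is $G^{-1}(x+\nabla_\lambda\Theta-2t\lambda)$. Write its $j$th component as $L(u_j+r_j-m_j)$, with $m_j\in\mathbb Z$ and $|r_j|\le\frac12$.

Suppose first that $|r_j|\ge\delta$ for at least $\delta L$ regular modes, where $\delta>0$ is fixed. By \eqref{taylor}, the summand of \eqref{I} is $\prod_je^{ik_jL(r_j-m_j)}\chi_j(k_j)$, taken over the regular modes, times a function which is holomorphic in their $k_j$ and bounded by $e^{CL}$. Here $\chi_j$ is the cut-off of the mode $\nu_j$. Sum by parts $J$ times in each of $\lceil\delta L\rceil$ variables with $|r_j|\ge\delta$. Each step gives a factor $|e^{2\pi ir_j}-1|^{-1}\le1/(4\delta)$ and a difference with step $2\pi/L$. A derivative costs $O(L^{2/3})$ if it falls on $\chi_j$, and $O(L^{1/2})$, by Cauchy's estimate, if it falls on the holomorphic factor. Hence
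\begin{equation}
|I|\le e^{CL}L^N\bigl(C_{J,\delta}\,L^{-J/3}\bigr)^{\delta L},
\end{equation}
which is negligible, since $J$ is arbitrary.

It remains to show that the hypothesis of the lemma implies this situation for some $\delta$ and all large $L$. If it did not, there would be a sequence with more than $\epsilon L$ misplaced head modes and $L^{-1}\sum|r_j|\to0$. Put $z_j=x_j/L+m_j$ and $\tilde u_j=u_j+r_j$. On $\Delta$ we have $\st(z_j-z_l)=m_j-m_l+\frac12\sgn(j-l)$, and $\partial\Theta/\partial\lambda_j=\frac12\sum_l\sgn(j-l)\varphi_{jl}$. The definition of $r_j$ and $m_j$ therefore becomes
\begin{equation}\label{stat}
\Bigl(1+\frac1L\sum_l\varphi_{jl}\Bigr)\tilde u_j=z_j-2\tau\lambda_j+\frac1L\sum_l\varphi_{jl}\bigl[\st(z_j-z_l)+\tilde u_l\bigr].
\end{equation}
For $a=0$ or $\ell$, define a function $\tilde b_a$ by
\begin{equation}\label{btilde}
\Bigl(1+\frac1L\sum_l\varphi(\lambda-\lambda_l)\Bigr)\tilde b_a(\lambda)=a-2\tau\lambda+\frac1L\sum_l\varphi(\lambda-\lambda_l)\bigl[\st(a-z_l)+\tilde u_l\bigr].
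\end{equation}
Now $\varphi>0$ and $\st$ is non-decreasing. Comparing the two equations, we see that for any integer $m$ the inequality $z_j<a+m$ implies $\tilde u_j<\tilde b_a(\lambda_j)+m$, and likewise with both inequalities reversed. Thus
\begin{equation}\label{match}
\st(a-z_j)=\st(\tilde b_a(\lambda_j)-\tilde u_j)\qquad\text{for every }j .
\end{equation}
Substituting in \eqref{btilde}, we find that $\tilde b_a$ solves \eqref{curve} exactly for the measure $L^{-1}\sum\delta_{(\tilde u_j,\lambda_j)}$. These measures converge to $\rho$, so $\tilde b_a\to b_a$ uniformly by Lemma 2. But $\st(\ell-z_j)-\st(-z_j)$ is $1$ for $j\le N_1$ and $0$ otherwise. By \eqref{match}, a regular head mode with small $r_j$ can be misplaced only if it lies near the boundary of $\Omega$. The boundary has measure zero, so only $o(L)$ head modes are misplaced, which is a contradiction. $\square$

\medskip
Call $(x_j,\nu_j,k_j)_{j\le N_1}$ the left variables, and the others the right variables.

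\medskip\noindent\textbf{Lemma 4.} \emph{Fix $N_1$, the frozen modes on each side, and the number of modes on each side in each active window. Up to a uniformly negligible error, $I$ is then a sum of $e^{o(L)}$ products of a function of the left variables and a function of the right variables.}

\medskip\noindent\emph{Proof.} It is enough to prove this for $Ae^{iY}$, since the other factors in \eqref{I} are products. Split $Y=Y_1+Y_2$, where
\begin{equation}
Y_2=\sum_{j>N_1}\lambda_jx_j+\frac12\sum_{j>l>N_1}\theta(\lambda_j-\lambda_l).
\end{equation}
The functions $A$ and $Y_1$ depend on the right variables only through the unordered set of their $k_j$. The function $Y_2$ has the same property with the sides exchanged. We treat $Ae^{iY_1}$; the argument for $e^{iY_2}$ is the same.

List the right variables $\kappa_j$ by windows, as a vector $\kappa''$, and write $\kappa'$ for the left ones. For given left positions and modes, $A$ and $Y_1$ are holomorphic in $(\kappa',\kappa'')$ and symmetric in the entries of $\kappa''$ within each window. The expansion \eqref{taylor} holds for $Y_1$. The derivative of $Y_1$ at $\kappa=0$ with respect to an entry of $\kappa''$ is real, is $O(L^2)$, and is the same throughout a window. Round these derivatives down to integers, obtaining a vector $y$. As there are $O(L^{1/2}\log L)$ active windows, $y$ takes $e^{o(L)}$ values, and which value it takes is a condition on the left variables. For fixed $y$,
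\begin{equation}
Ae^{iY_1}=\exp\bigl(iY_1(p)+i\nabla_{\kappa'}Y_1(p)\cdot\kappa'\bigr)\;e^{iy\cdot\kappa''}\;Z(\kappa',\kappa''),
\end{equation}
where $Z$ is holomorphic and bounded by $e^{CL}$ for $|\kappa|_\infty\le h$, and has the same symmetry.

Replace $Z$ by its Taylor polynomial of total degree $d=\lceil L\log^2L\rceil$. For $|\kappa|_\infty\le h/2$ the error is at most $e^{CL}2^{-d}$, which is negligible. As a function of $\kappa''$ this polynomial lies in a fixed space, that of the polynomials of degree at most $d$ which are symmetric within each window. A basis is labelled by one partition for each window, with total size at most $d$. If there are $m$ windows, then for any $v>0$ the dimension is at most
\begin{equation}
e^{vd}\prod_{j\ge1}(1-e^{-jv})^{-m}\le\exp\Bigl(vd+\frac{\pi^2m}{6v}\Bigr).
\end{equation}
With $v=L^{-1/4}$ this is $e^{o(L)}$. Expanding in the basis gives the required sum of products. $\square$

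\medskip
We can now assemble the estimate. Let a basis vector have inside modes $\omega_1$ and outside modes $\omega_2$. For a given ordering and a given $N_1$, let $X_1\subset\omega_1$ and $X_2\subset\omega_2$ be the misplaced modes. By Lemma 3 we may discard all terms in which these contain more than $\epsilon L$ head modes. The head has $O(RL)$ modes in all. So at most $4^{|\omega_T|}e^{\epsilon'L}$ pairs $(X_1,X_2)$ remain, where $\epsilon'\to0$ with $\epsilon$.

Fix such a pair. The modes on the left are $(\omega_1\setminus X_1)\cup X_2$, and depend on $\omega_1$ alone. Those on the right depend on $\omega_2$ alone. The data held fixed in Lemma 4 are determined by the pair and the pattern. The sign of the ordering also factorises: move $X_1$ to the end of $\omega_1$ and $X_2$ to the front of $\omega_2$, exchange these two blocks, and then permute each side separately. Lemma 4 now shows that $V$ differs negligibly in norm from an operator
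\begin{equation}
V_0=\sum_{m=1}^rV_m'\otimes V_m'',\qquad r\le4^{|\omega_T|}e^{\epsilon'L+o(L)},
\end{equation}
where $V_m'$ maps $\mathcal H_1$ to the Fock space of the interval, and $V_m''$ maps $\mathcal H_2$ to that of its complement.

Since $\|V_0\|\le2$, both $V_0$ and its adjoint send a unit product vector to a vector of rank at most $r$ and length at most $2$. Hence $\|V_0\Phi\|_1\le2\sqrt r\,\|\Phi\|_1$ and, by duality, $\|V_0\Phi\|_\infty\le2\sqrt r\,\|\Phi\|_\infty$. Therefore
\begin{equation}
\|V_0\Phi\|_\sigma\le\|V_0\Phi\|_1^{1/\sigma}\|V_0\Phi\|_\infty^{1-1/\sigma}\le2\sqrt r\,\mathcal N^{1/\sigma}\mathcal N'^{1/2}.
\end{equation}
The remainder $(V-V_0)\Phi$ has negligible length. Its rank is at most $L^{CL}$, because $V\Phi$ is a combination of at most $L^N$ Bethe states and $V_0\Phi$ has rank at most $r\mathcal N$. So all its Schatten norms are negligible. As $\epsilon$ is arbitrary, \eqref{prop} follows.

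\section{The variational formula}\label{s6}

We prove Theorem 1, with $\sigma=2\alpha$. Let patterns converge to $\rho$. Then \eqref{ratio} and \eqref{W0} give, uniformly for $k$ in the windows of the pattern,
\begin{gather}\label{amp}
W_0(k)=e^{-L\mathcal C_R+o(L)}\prod_{\nu\in\omega_T}\gamma(p_\nu),\\
\mathcal C_R=\frac n2\log\frac{ec}n+\frac14\iint g\rho+\frac12\iint_{|k|>R}\rho\log\gamma(|k|).\nonumber
\end{gather}
Here we have used three facts. The brackets in \eqref{W0} are bounded and converge. The singularity of $\log\gamma$ at zero is uniformly integrable, because the modes have bounded density. Replacing $k_j$ by $p_j$ changes $\sum\log\gamma$ by $O(L^{1/2}\log L)$. We also have
\begin{equation}\label{count}
\limsup\frac{\log\mathcal N}L\le\iint_{\Sigma,\,k\le R}s,\qquad\limsup\frac{\log\mathcal N'}L\le\iint_{\Sigma',\,k\le R}s .
\end{equation}
To see this, cover the region $0<k\le R$ by a fixed grid of rectangles. Bound the product of binomial coefficients in each rectangle by a single one, apply Stirling's formula, and refine the grid. The rectangles which meet the boundary of $\Sigma$ have small total area. Note that $s$ is integrable, since $\eta(f)\le2f\log(1+|\lambda|)+(1+|\lambda|)^{-2}$.

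First we bound $\|\Psi_t\|_\sigma$ from above. Each Bethe state has $\|\psi_k\|_\sigma\le2^{N/2}$. By \eqref{W0}, the part of \eqref{expand} which violates \eqref{tight} has norm at most
\begin{equation}
e^{CL-BL/2}\prod_{k\in\mathcal Q,\,k>0}\bigl(1+\gamma(k)\sqrt{1+k}\bigr)\le e^{C'L-BL/2},
\end{equation}
with $C'$ independent of $B$. We take $B$ so large that this can be ignored. The rest of $\Psi_t$ is a sum of terms $\Psi_\pi$, one for each pattern $\pi$. Give $\pi$ the weight $\prod_{k\in F}2\gamma(k)$. The weights of all the patterns add up to $e^{o(L)}$. It is therefore enough to bound the largest ratio of $\|\Psi_\pi\|_\sigma$ to the weight of $\pi$.

Take maximising patterns, and pass to a subsequence which realises the upper limit and converges to a profile $\rho$. Fix $R$, decompose $\Psi_\pi$ according to $\omega_T$, and apply \eqref{prop} and \eqref{amp} to each term. The sum over tails is
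\begin{equation}
\sum_{\omega_T}\prod_{\nu\in\omega_T}2\gamma(p_\nu)\le e^{CL/R}\prod_{k\in F}2\gamma(k).
\end{equation}
With \eqref{count} we obtain
\begin{equation}
\limsup\frac1L\log\|\Psi_t\|_\sigma\le\frac1\sigma\iint_\Sigma s+\frac12\iint_{\Sigma'}s-\mathcal C_R+\frac CR .
\end{equation}
As $R\to\infty$ the right side tends to $\Gamma_\alpha[\rho]/\sigma$.

For the lower bound let $\rho$ be any profile. In each box of regular modes, occupy a fraction equal to the mean of $f$ over the corresponding rectangle of the $(u,k)$ plane, rounding down. This uses between $N/2-o(L)$ and $N/2$ modes. Make up the difference with regular modes having $p_\nu\le4\pi n$. These patterns satisfy \eqref{tight} for some $B$.

They converge to $\rho$. Indeed any limit has the same distribution $f\,du\,dk/2\pi$, and this determines $\Lambda=\xi^{-1}$ through
\begin{equation}
k=\Lambda(k)+\iint\theta\bigl(\Lambda(k)-\Lambda(k')\bigr)f(u',k')\,\frac{du'\,dk'}{2\pi}.
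\end{equation}
To see that it does, subtract the equations for two solutions, multiply by their difference and integrate against $f$. Since $\theta$ is odd and increasing, the difference vanishes wherever $f>0$, and hence everywhere.

For these patterns the concavity of $\eta$ gives the inequalities opposite to \eqref{count}, with lower limits. The construction and \eqref{amp} also give
\begin{equation}
\liminf\frac1L\log\min W_0\ge-\frac n2\log\frac{ec}n-\frac14\iint g\rho .
\end{equation}
Fix $R$ and a tail, and use $\Xi=Ue^{-itE}\Phi$ as a test vector. The coefficient of a paired basis vector in $e_\omega$ is $|\det(e_\nu(k_j))|^2$. These coefficients are non-negative and add up to one. Since all the overlaps \eqref{overlap} have the same phase,
\begin{equation}
|\langle\Xi,\Psi_t\rangle|\ge\mathcal N\mathcal N'\min W_0 .
\end{equation}
Apply H\"older's inequality, and bound $\Xi$ by \eqref{prop} with $W=1$ and the conjugate index. The result is
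\begin{equation}
\|\Psi_t\|_\sigma\ge2^{-|\omega_T|}\,e^{-o(L)}\,\mathcal N^{1/\sigma}\mathcal N'^{1/2}\min W_0 .
\end{equation}
Let $L\to\infty$ and then $R\to\infty$. We obtain $\liminf L^{-1}\log\|\Psi_t\|_\sigma\ge\Gamma_\alpha[\rho]/\sigma$, and Theorem 1 is proved.

\section{Growth rate and saturation}\label{s7}

Before proving Theorem 2 we must solve \eqref{TBA} and \eqref{TBAa}. Put $x=\lambda/c$. The operator $T$ is convolution with a Poisson kernel, so $T\log(x^2+y^2)=\log(x^2+(y+1)^2)$ for $y\ge0$. For an integer $m\ge2$ the function
\begin{equation}
K_0=\sum_{j=0}^{m-1}\log\frac{x^2+m^2}{x^2+j^2/4}
\end{equation}
is positive and integrable, and a telescoping sum gives $TK_0-K_0-g\le2-2\log(x^2+m^2/4)$. Given a constant $C_1$, let $K_1=e^{C_1+2\alpha+1}(x^2+m^2/4)^{-2\alpha}$, and take $m$ so large that $K_1\le1$. Then $\hat K=\alpha K_0+K_1$ is integrable and satisfies
\begin{equation}
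\log\bigl[1+e^{C_1-\alpha g+T\hat K}\bigr]\le\log\bigl[1+e^{\alpha K_0}K_1\bigr]\le\hat K .
\end{equation}
With $\alpha=1$ this is a supersolution of \eqref{TBA}, and monotone iteration from zero gives $K_*$. Since $TK_*$ is bounded, $f_*\le Ce^{-g}$. So $\hat K$, with a suitable $C_1$, is also a supersolution of \eqref{TBAa} for either parity. Iteration from $-\alpha K_*$ on $\lambda>0$ gives $\mathcal K$ and $\mathcal L$. In each of the three equations, the difference $\delta$ of two integrable solutions has $|\delta|<T|\delta|$ almost everywhere on the set where $\delta\ne0$, so integration shows that $\delta=0$. The functions $\mathcal K$ and $\mathcal L$ are $O(|\lambda|^{-\min(4,4\alpha)})$ at infinity.

We shall often use the following remark. If $0\le\hat f\le1$ is integrable, then $\sup T\hat f<1$, because $T\hat f$ is continuous, is less than one, and vanishes at infinity. Thus any integrable occupation function determines a bounded $\rho_s$, through the linear equation $\rho_s=1/2\pi+T(\bar f\rho_s)$.

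Write $D(f\|f')=f\log(f/f')+(1-f)\log[(1-f)/(1-f')]$. For a profile of any density $n'$, eq.~\eqref{TBA} gives
\begin{equation}
\iint(s-g\rho)+2n'\log\frac nc=\int\frac{d\lambda}{2\pi}K_*-\iint\rho_sD(f\|f_*).
\end{equation}
The right side is greatest for the profile $\rho_*$ with $f=f_*$. By Theorem 1 with $\alpha=1$, the supremum of the left side at given $n'$ is $2n'\log(en/n')$, which has its only maximum at $n'=n$. Hence $\rho_*$ has density $n$, and for all profiles of this density
\begin{equation}\label{rel}
\Gamma_\alpha[\rho]=(1-\alpha)\iint_\Sigma s-\alpha\iint_{\lambda>0}\rho_sD(f\|f_*).
\end{equation}

The two limits are treated together. For \eqref{slope} let $\mathcal M=\mathcal L$ and $\varepsilon=\tau$, and for \eqref{sat} let $\mathcal M=\mathcal K$ and $\varepsilon=\ell$. Let $\Gamma^0$ denote the right side of the formula to be proved. Put $z=T\mathcal M$ and, for $\lambda>0$, $f_\alpha=f_*^\alpha e^{z-\mathcal M}$, extended as an even function. By \eqref{TBAa} we have $1-f_\alpha=(1-f_*)^\alpha e^{-\mathcal M}$, and so \eqref{rel} becomes $\Gamma_\alpha[\rho]=\mathcal J-\mathcal D$, where
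\begin{equation}
\mathcal J=\iint_\Sigma(\mathcal M\rho_s-z\rho),\qquad
\mathcal D=\iint_\Sigma\rho_sD(f\|f_\alpha)+\alpha\iint_{\Sigma'}\rho_sD(f\|f_*)\ge0 .
\end{equation}
Let $\mathcal P_B$ be the set of profiles with $\iint\rho\log(1+|\lambda|)\le B$. It is convex and weakly compact. We claim that
\begin{equation}\label{claim}
\mathcal J=\varepsilon\Gamma^0+o(\varepsilon+\mathcal D)\qquad\text{as }\varepsilon\downarrow0,\text{ uniformly on }\mathcal P_B .
\end{equation}

Take first $\varepsilon=\tau$. At $\tau=0$ the curves $b_a$ are even, by uniqueness. By Lemma 2 and compactness, $b_a(-\lambda)-b_a(\lambda)=4\tau\lambda+o(1)$ uniformly. The gaps $b_\ell-b_0$ and $b_1-b_\ell$ are bounded below by a positive constant. So for $0<\lambda<1/(C\tau)$ the section of $\Sigma$ is the disjoint union of the arcs from $b_a(\lambda)$ to $b_a(-\lambda)$, $a=0,\ell$. In the notation of \eqref{odd}, the integrand of $\mathcal J$ at such $\lambda$ is $\sum_a(\mathcal Lw_a-zq_a)$. For larger $\lambda$, both this expression and the true integrand are bounded by $C\tau\lambda(|\mathcal L|+|z|\bar\rho)$. The integral of this bound over $\lambda>1/(C\tau)$ is $o(\tau)$, because $\lambda\mathcal L$ is integrable for $\alpha>\frac12$ and $z=O(\lambda^{-2})$. Finally, \eqref{odd} and the symmetry of $T$ give
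\begin{equation}
\int_0^\infty(\mathcal Lw_a-zq_a)\,d\lambda=\frac{2\tau}\pi\int_0^\infty\lambda\mathcal L\,d\lambda ,
\end{equation}
whatever the profile. This proves \eqref{claim} in the first case.

Now take $\varepsilon=\ell$, and use \eqref{even} with $a=0$, $a'=\ell$. It gives $\int(\mathcal Kw-zq)\,d\lambda=\ell\Gamma^0$. This integral differs from $\mathcal J$ only on the set $\mathcal E$ of those $\lambda$ for which $\Omega_\lambda$ meets $\Omega_{-\lambda}$, so
\begin{equation}
|\mathcal J-\ell\Gamma^0|\le2\sup w\int_{\mathcal E}(|\mathcal K|+|z|)\,d\lambda .
\end{equation}
Along any convergent sequence of profiles with $\ell\to0$, both $b_0$ and $b_\ell$ tend to one analytic curve $b$. Since $\tau>0$, the function $b(-\lambda)-b(\lambda)$ is unbounded, so it is an integer only on a discrete set. The last integral therefore tends to zero, uniformly on $\mathcal P_B$. To bound $w$, use the entropy inequality
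\begin{equation}\label{ent}
yf\le D(f\|f')+\log\bigl(1+(e^y-1)f'\bigr)
\end{equation}
with $y=1$ and $f'=f_\alpha$ or $f_*$. It gives $q\le\hat fw+q'$, where $\hat f\le1$ is a fixed integrable function and $\int q'\le C\mathcal D$. Eq.~\eqref{even} then yields $\sup w\le C(\ell+\mathcal D)$, and \eqref{claim} follows.

Next we construct a profile with $\mathcal D=O(\varepsilon^2)$. For real $\zeta$ write $f^{(\zeta)}=e^\zeta f/(1-f+e^\zeta f)$. Given $\rho\in\mathcal P_B$, form the occupation function equal to $f_\alpha^{(\zeta)}$ on its set $\Sigma$ and on the mirror image of $\Sigma$, and to $f_*^{(\zeta)}$ elsewhere. The densities $n_1,n_2$ belonging to any two occupation functions satisfy
\begin{equation}\label{mass}
n_1-n_2=2\pi\int(\bar f_1-\bar f_2)\,\rho_{s,1}\,\rho_{s,2}\,d\lambda ,
\end{equation}
by the symmetry of $T$. So the density increases strictly from $0$ to $\infty$ with $\zeta$, and equals $n$ at one value, which is bounded independently of $\Sigma$. The new occupation function is bounded by a fixed $\hat f\le1$ which is $O(|\lambda|^{-\min(4,4\alpha)})$. For large $B$ we thus have a map of $\mathcal P_B$ into itself. It is continuous, since by Lemma 2 the indicator function of $\Sigma$ converges almost everywhere when $\rho$ converges. The Schauder--Tychonoff theorem gives a fixed point.

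At the fixed point $|q|\le\hat f|w|$ and $|q_a|\le\hat f|w_a|$. By \eqref{odd} or \eqref{even}, the section of $\Sigma$ at $\lambda$ has length at most $C\tau(1+\lambda)$ in the first case, and $C\ell$ in the second. In either case $\iint_\Sigma\hat f=O(\varepsilon)$. Comparing with $\rho_*$ by means of \eqref{mass}, we find $\zeta=O(\varepsilon)$. Since $D(f^{(\zeta)}\|f)\le C\zeta^2f$, it follows that $\mathcal D=O(\varepsilon^2)$. Eq.~\eqref{claim} now gives $\Gamma_\alpha(\ell,\tau)\ge\varepsilon\Gamma^0-o(\varepsilon)$.

For the opposite inequality, note that $|\mathcal J|\le C$ for every profile. In the supremum \eqref{main} we may therefore assume $\mathcal D\le C$. By \eqref{ent} with $y=\frac12\log(1+|\lambda|)$, these profiles all lie in one set $\mathcal P_B$. For them \eqref{claim} gives $\mathcal J-\mathcal D\le\varepsilon\Gamma^0+o(\varepsilon)$. This completes the proof of Theorem 2.

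\section{Conclusions}

We have found the R\'enyi entropies of the QNLS after a quench from the condensate, throughout the crossover from linear growth to saturation and including the later revivals on the ring. Eq.~\eqref{rel} shows why they do not obey a quasi-particle formula with fixed velocities. For $\alpha\ne1$ the trace of $\varrho^\alpha$ is dominated by an exponentially improbable profile. The shared pairs in that profile have a different occupation function, and this in turn changes the velocities which decide whether a pair is shared. The exchange of space and time in ref.~\cite{BKALC} appears here as the passage from the even equation \eqref{even} to the odd equation \eqref{odd}.

Some questions remain open. Our errors are $o(L)$, which does not allow the ring to be made infinite before the time and the interval. The lower bound uses H\"older's inequality, and so stops at $\alpha=\frac12$. We have also not shown that the maximising profile is unique at intermediate times. If it is not, $\Gamma_\alpha(\ell,\tau)$ may have singularities which no free model displays.

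\end{document}
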